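\documentclass[a4paper,11pt]{amsart}

\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{subsec}[thm]{}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ch}{ch}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
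\newcommand{\kbar}{{\bar k}}
\newcommand{\Xbar}{{\overline X}}

\begin{document}

\title[Cycles on flag varieties]
{The defect of the Hasse principle for algebraic cycles on flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective homogeneous space of a semisimple group over a number field $k$.
We show that a geometric cycle class on $X$ can be rational over all completions of $k$
without being rational over $k$, even for a group of inner type.
We compute the defect in codimension $2$ for products of twisted Grassmannians $\mathrm{Gr}(2,4)$
in terms of the Brauer group of $k$, and we show that reciprocity in \'etale cohomology does not explain it.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

Let $X$ be a \emph{flag variety} over a number field $k$,
that is, a projective homogeneous space of a semisimple $k$-group.
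The Chow group $\CH^i(\Xbar)$ is free on the Schubert classes of codimension $i$.
A Galois invariant element of $\CH^i(\Xbar)$ is called \emph{rational over} a field $F\supset k$
if it comes from $\CH^i(X_F)$. Consider the finite abelian group
\[
\Sha^i(X)=\frac{\{\text{classes rational over $k_v$ for all places $v$ of $k$}\}}
{\{\text{classes rational over $k$}\}}.
\]
We say that $X$ satisfies the \emph{Hasse principle for cycles} if $\Sha^i(X)=0$ for all $i$.

Several results suggest that every flag variety should satisfy this principle.
The Hasse principle holds for rational points on flag varieties (Harder \cite{Harder}),
and the Hasse--Brauer--Noether theorem gives $\Sha^1(X)=0$.
Borovoi, Semenov and Zhykhovich \cite{BSZ} proved a Hasse principle for binary motivic summands of quadrics.
There is also a general conjecture of Colliot-Th\'el\`ene \cite{CT95,CT99}, recalled in \ref{ss:conj} below.
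It predicts that a family of local cycles which is orthogonal to the \'etale cohomology of $X$
can be approximated by a global cycle.

Here we show that the Hasse principle for cycles is false, already in codimension $2$ and for groups of inner type.
For a central simple algebra $A$, let $\SB_r(A)$ denote the variety of right ideals of $A$ of reduced dimension $r$.
If $A$ has degree $4$, then $\SB_2(A)$ is a form of the four-dimensional quadric $\mathrm{Gr}(2,4)$.
Our main result computes $\Sha^2$ for products of these varieties.

\begin{thm}[Theorem \ref{t:main}]\label{t:main-intro}
Let $A_1,\dots,A_m$ be central simple algebras of degree $4$ and exponent $4$ over a number field $k$, and let
$X=\SB_2(A_1)\times\dots\times\SB_2(A_m)$.
Let $\Phi\subset\Br k$ be the subgroup generated by the classes $[A_i]$,
and let $\Omega$ be the set of their images in $\Phi/2\Phi$.
Then there is a canonical isomorphism
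\[
\Sha^2(X)\cong\ker\bigl[\FF_2^{\,\Omega}\to 2\Phi\bigr],
\]
where the basis vector corresponding to $[A_i]$ is sent to $2[A_i]$.
\end{thm}

\begin{ex}\label{ex:main}
Choose three finite places of $k$. Let $A_1$ and $A_2$ be the division algebras whose invariants at these places are
$(\frac14,\frac34,0)$ and $(\frac34,\frac34,\frac12)$, and which are split at all other places.
Then $\Omega$ and $2\Phi$ both have two elements.
Thus the eightfold $X=\SB_2(A_1)\times\SB_2(A_2)$ has $\Sha^2(X)\cong\ZZ/2$.
In terms of the tautological bundles $V_1,V_2$ on $\Xbar$, the nonzero element is represented by
\[
c_1(V_1)c_1(V_2)+2c_2(V_1)+2c_2(V_2).
\]
\end{ex}

The next theorem shows that reciprocity does not detect these classes.

\begin{thm}[Theorem \ref{t:rec}]\label{t:rec-intro}
Let $X$ be a flag variety of inner type over a number field $k$, split at all real places.
Let $z_v\in\CH^i(X_{k_v})$ be local cycles which all have the same class in $\CH^i(\Xbar)$.
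Then the family $(z_v)$ is orthogonal to the \'etale cohomology of $X$.
Consequently, Colliot-Th\'el\`ene's conjecture predicts that $\Sha^i(X)=0$,
and it fails for the flag variety of Example \ref{ex:main}.
\end{thm}

In Theorem \ref{t:main-intro} the group $\Sha^2(X)$ can have arbitrarily large rank:
take many algebras whose tensor squares are Brauer equivalent.
The exponent of $\Sha^2(X)$ behaves differently for inner and for outer type.

\begin{thm}[Theorems \ref{t:inner} and \ref{t:outer}]\label{t:size-intro}
Let $k$ be a number field.
\begin{enumerate}
\item If $X$ is a flag variety of inner type over $k$, then $8\cdot\Sha^2(X)=0$.
If moreover the Tits algebras of the group generate a cyclic subgroup of $\Br k$, then $\Sha^2(X)=0$.
\item For every $n\ge 2$ there is a flag variety $X$ of outer type over $k$
such that $\Sha^2(X)$ has an element of order $n$.
\end{enumerate}
\end{thm}

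We study cycles of codimension $2$ through Chern classes and the $K$-theory computed by
Quillen \cite{Quillen}, Levine--Srinivas--Weyman \cite{LSW} and Panin \cite{Panin}.
This method was used by Karpenko \cite{Karpenko} and Peyre \cite{Peyre}.
The map $\partial$ of \S\ref{s:obstruction} is an elementary substitute for a differential in a spectral sequence of Kahn \cite{Kahn}.
Quadratic expressions similar to our classes $\xi(t)$ occur in Merkurjev's computation \cite{Merkurjev}
of degree $3$ invariants of algebras with linear relations.
Twisted $K$-theory was used by Hotchkiss \cite{Hotchkiss} to show that certain Hodge classes on Severi--Brauer schemes are not algebraic.

\begin{rem}
By the projective bundle formula, $\Sha^2(X)$ is a direct summand of $\Sha^i(X\times\PP^{i-2})$.
So the Hasse principle for cycles fails in every codimension $i\ge2$.
The groups in our examples are not absolutely simple.
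We do not decide whether the principle holds in all codimensions for absolutely simple groups.
\end{rem}

\noindent\emph{Notation.}
Throughout, $k$ is a number field, $\kbar$ is an algebraic closure of $k$, and $k_v$ is the completion at a place $v$.
We write $X_F=X\times_kF$ and $\Xbar=X_\kbar$.
For a flag variety $X$, the Chow groups of $\Xbar$ and the Grothendieck group $K(\Xbar)$
do not change under extensions of $\kbar$. We use this to regard cycles and bundles on $X_F$ as having classes on $\Xbar$.
We denote by $R^i(X,F)\subset\CH^i(\Xbar)$ the group of classes rational over $F$.

We say that $X$ is of \emph{inner type}, or \emph{split}, if it is homogeneous under a semisimple group with this property.
For $X$ of inner type the Galois group acts trivially on $\CH^i(\Xbar)$.

We write $\ind\alpha$ for the index of a Brauer class $\alpha$.
Over $k$ and over $k_v$ the index of a class equals its order.
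We write $\mathrm{v}_p$ for the $p$-adic valuation on $\QQ$.

\section{Preliminaries on cycles and vector bundles}\label{s:prelim}

This section collects standard facts in the form in which we need them.

\begin{lem}\label{l:basic}
Let $X$ be a flag variety of inner type over $k$.
\begin{enumerate}
\item\label{it:split} Suppose that $X$ is split by an extension of degree $M$, and let $F\supset k$ be a field.
Then $M$ kills the kernel and the cokernel of $\CH^i(X_F)\to\CH^i(\Xbar)$.
\item\label{it:ext} For a finite extension $k'/k$, the kernel of $\Sha^i(X)\to\Sha^i(X_{k'})$ is killed by $[k':k]$.
\item\label{it:low} We have $\Sha^0(X)=\Sha^1(X)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
A split flag variety is cellular, so its Chow groups coincide with the geometric ones.
Now \eqref{it:split} and \eqref{it:ext} follow by restriction and norm.
For \eqref{it:low}, use the exact sequences $\Pic X_F\to\Pic\Xbar\to\Br F$, which are functorial in $F$,
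and the injectivity of $\Br k\to\prod_v\Br k_v$.
\end{proof}

\begin{subsec}\label{ss:c2}
\emph{Cycles of codimension $2$.}
Let $Z$ be an integral subvariety of codimension $2$ in a smooth variety.
Then $c_1(\mathcal O_Z)=0$ and $c_2(\mathcal O_Z)=-[Z]$, see \cite[\S15.3]{Fulton}.
Hence for every $\xi\in R^2(X,F)$ there is $y\in K(X_F)$ such that, on $\Xbar$,
\[
c_1(y)=0,\qquad \xi=-c_2(y)=\ch_2(y).
\]
\end{subsec}

\begin{subsec}\label{ss:panin}
\emph{Panin's theorem.}
Let $X$ be a flag variety of inner type. By \cite{Panin}, the group $K(\Xbar)$ has a $\ZZ$-basis $(y_w)$,
with a Tits algebra $T_w$ attached to each $y_w$, such that for every field $F\supset k$
\[
\operatorname{im}\bigl[K(X_F)\to K(\Xbar)\bigr]=\bigoplus_w\ZZ\cdot\ind(T_w\otimes_kF)\,y_w .
\]
\end{subsec}

\begin{subsec}\label{ss:SB}
\emph{Products of generalized Severi--Brauer varieties.}
Let
\[
X=\SB_{r_1}(A_1)\times\dots\times\SB_{r_m}(A_m).
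\]
Then $\Xbar$ is a product of Grassmannians. Let $V_i$ be the tautological bundle of rank $r_i$ on the $i$-th factor, and put
\[
a_i=c_1(V_i),\qquad b_i=c_2(V_i),\qquad \alpha_i=[A_i]\in\Br k .
\]
For $u\in\ZZ^m$ put $\alpha(u)=\sum u_i\alpha_i$, and let $\alpha_F(u)$ be its image in $\Br F$.

A representation of $\prod\GL_{r_i}$ defines a vector bundle $W_0$ on $\Xbar$.
We say that $W_0$ has \emph{degree} $u$ if the center $\mathbb G_m^m$ acts by the character $u$.
In this case $W_0^{\oplus\mu}$ descends to $X_F$ whenever $\mu$ is a multiple of $\ind\alpha_F(u)$.
We call such a bundle $W_0^{\oplus\mu}$ \emph{admissible over $F$}. Its Chern classes are rational over $F$.

For the basis $(y_w)$ one can take certain tensor products of Schur functors of the $V_i$.
The algebra attached to a basis element of degree $u$ then has class $\alpha(u)$, up to a sign convention.
See \cite{LSW} and \cite{Panin}.
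If all $r_i$ equal $1$, one can take the line bundles $\mathcal O(u_1,\dots,u_m)$ with $0\le u_i<\deg A_i$,
see \cite[\S8]{Quillen}.
\end{subsec}

\begin{lem}\label{l:gen}
Let $X$ be as in \ref{ss:SB}. The group $R^2(X,F)$ is generated by the classes $c_2(W)$ and $c_1(W)c_1(W')$,
where $W$ and $W'$ are admissible over $F$ and each of them is a sum of copies of one tensor product of Schur functors.
\end{lem}

\begin{proof}
By \ref{ss:panin} and \ref{ss:SB}, these bundles generate the image of $K(X_F)$.
Apply \ref{ss:c2} and the formulas
\[
c_2(y+y')=c_2(y)+c_2(y')+c_1(y)c_1(y'),\qquad c_2(-y)=c_1(y)^2-c_2(y).\qedhere
\]
\end{proof}

\section{The cohomological obstruction $\partial$}\label{s:obstruction}

In this section we attach to a class of codimension $2$ an obstruction to its rationality, with values in a sum of Brauer groups.
Let $X$ be as in \ref{ss:SB}, and assume that $\deg A_i\ge r_i+2$ for all $i$.

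\begin{subsec}\label{ss:partial}
\emph{The definition of $\partial$.}
Let $x_{i1},\dots,x_{ir_i}$ be the Chern roots of $V_i$.
The relations in the Chow ring of $\mathrm{Gr}(r,n)$ begin in degree $n-r+1$.
So for $q\le2$ we can identify $\CH^q(\Xbar)$ with the group of integral forms of degree $q$ in the $x_{il}$
which are symmetric in each of the $m$ sets of variables.
Thus $\CH^1(\Xbar)$ has basis $(a_i)$, and $\CH^2(\Xbar)$ has a basis consisting of the $a_ia_j$ with $i\le j$
and the $b_i$ with $r_i\ge2$.

Consider the derivations $\partial_i=\sum_l\partial/\partial x_{il}$. They satisfy
\begin{equation}\label{e:der}
\partial_ia_i=r_i,\qquad \partial_ib_i=(r_i-1)a_i,\qquad \partial_ia_j=\partial_ib_j=0\quad(j\ne i).
\end{equation}
For a field $F\supset k$ and $q=1,2$ we define
\[
\partial_F\colon\CH^q(\Xbar)\to\CH^{q-1}(\Xbar)\otimes\Br F,\qquad
\partial_F\xi=\sum_i\partial_i\xi\otimes[A_i\otimes_kF].
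\]
We write $\partial=\partial_k$, and we denote by $E(X)$ the kernel of $\partial$ on $\CH^2(\Xbar)$.
\end{subsec}

\begin{lem}\label{l:obs}
If $\xi\in R^2(X,F)$, then $\partial_F\xi=0$. Consequently
\[
R^2(X,k)\ \subset\ \bigcap_vR^2(X,k_v)\ \subset\ E(X).
\]
\end{lem}

\begin{proof}
Let $W=W_0^{\oplus\mu}$ be admissible over $F$, of degree $u$ and rank $N$.
The derivation $\partial_i$ takes the value $u_i$ on every Chern root of $W$. Hence
\[
\partial_Fc_1(W)=N\alpha_F(u),\qquad \partial_Fc_2(W)=(N-1)\,c_1(W)\otimes\alpha_F(u).
\]
Both expressions vanish, since $N$ and $c_1(W)$ are divisible by $\mu$, and $\mu\alpha_F(u)=0$.
The first assertion now follows from Lemma \ref{l:gen} and the Leibniz rule.
The second follows because $\CH^1(\Xbar)$ is free and $\Br k$ embeds in $\prod_v\Br k_v$.
\end{proof}

\section{Proofs: the case of algebras of degree $4$}\label{s:four}

In this section $X=\prod_{i=1}^m\SB_2(A_i)$, where each $A_i$ has degree $4$ and exponent $4$.
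We show that all classes in $E(X)$ are rational over every completion, and we determine which of them are rational over $k$.

\begin{subsec}\label{ss:xi}
Put $\beta_i=2\alpha_i$; this class has order $2$ in $\Br k$. Put
\[
q_i=a_i^2-4b_i=-c_2(V_i\otimes V_i^\vee).
\]
The class $q_i$ is rational over $k$, because $V_i\otimes V_i^\vee$ has degree $0$.
For $t\in\ZZ^m$ we set $a(t)=\sum t_ia_i$ and
\[
\xi(t)=\frac12\Bigl(a(t)^2-\sum_it_i^2q_i\Bigr)=\sum_{i<j}t_it_j\,a_ia_j+2\sum_it_i^2\,b_i .
\]
The class $a(t)$ is the first Chern class of the line bundle $L(t)=\bigotimes(\det V_i)^{\otimes t_i}$, which has degree $2t$.

Let $\varepsilon_1,\dots,\varepsilon_m$ be the standard basis of $\ZZ^m$, and also that of $\FF_2^m$.
For $F=k$ or $F=k_v$, let $\Phi_F\subset\Br F$ be the group generated by the images of the $\alpha_i$, and let
\[
C_F=\Bigl\{t\in\FF_2^m:\ \sum t_i\beta_i=0\text{ in }\Br F\Bigr\}.
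\]
We write $\Phi=\Phi_k$ and $C=C_k$.
Let $C_0\subset C$ be the span of the vectors $\varepsilon_i+\varepsilon_j$ such that $i\ne j$ and $\alpha_i+\alpha_j\in2\Phi$.
\end{subsec}

\begin{thm}\label{t:main}
With the notation of \ref{ss:xi}:
\begin{enumerate}
\item\label{it:main-E} A class in $\CH^2(\Xbar)$ is rational over every $k_v$ if and only if it lies in $E(X)$.
\item\label{it:main-iso} The map $t\mapsto\xi(t)$ induces an isomorphism $C/C_0\cong\Sha^2(X)$.
\end{enumerate}
\end{thm}

Since $\FF_2^m/C_0=\FF_2^{\,\Omega}$, assertion \eqref{it:main-iso} is a restatement of Theorem \ref{t:main-intro}.
We begin the proof by constructing rational classes.

\begin{lem}\label{l:rational}
Let $F=k$ or $F=k_v$.
\begin{enumerate}
\item\label{it:easy} The classes $a_i^2$, $2a_ia_j$ and $4b_i$ are rational over $F$.
\item\label{it:hom} The map $t\mapsto\xi(t)$ induces a homomorphism
\[
\xi_F\colon C_F\to\CH^2(\Xbar)/R^2(X,F).
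\]
\item\label{it:pair} If $i\ne j$ and $\alpha_i+\alpha_j\in2\Phi_F$, then $\xi_F(\varepsilon_i+\varepsilon_j)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Proof of \eqref{it:easy}.
For every $t\in\ZZ^m$ the class $\alpha_F(2t)$ has order at most $2$, hence index at most $2$.
So $a(t)^2=c_2(L(t)^{\oplus2})$ is rational.
Taking $t=\varepsilon_i$ and $t=\varepsilon_i+\varepsilon_j$, we see that $a_i^2$ and $2a_ia_j$ are rational.
So is $4b_i=a_i^2-q_i$.

Proof of \eqref{it:hom}.
Let $t,t'\in\ZZ^m$ reduce to elements of $C_F$.
Then $L(t)$ and $L(t')$ are admissible, so $a(t)$ and $a(t')$ are rational. Therefore
\[
\xi(t+t')-\xi(t)-\xi(t')=a(t)a(t')-\sum_it_it_i'q_i
\]
is rational. We obtain a homomorphism on the preimage of $C_F$ in $\ZZ^m$.
It vanishes on $2\ZZ^m$, since $\xi(2\varepsilon_i)=8b_i$ is rational.

Proof of \eqref{it:pair}.
There is $s\in\ZZ^m$ such that $t=\varepsilon_i+\varepsilon_j+2s$ satisfies $\alpha_F(t)=0$.
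The bundle $W=V_i\otimes V_j\otimes L(s)$ has degree $t$, so it is admissible.
Its Chern roots are $\frac12\bigl(a(t)\pm(x_{i1}-x_{i2})\pm(x_{j1}-x_{j2})\bigr)$, and $(x_{i1}-x_{i2})^2=q_i$.
Hence $c_2(W)=\frac12\bigl(3a(t)^2-q_i-q_j\bigr)$, and
\[
\xi(t)=c_2(W)-a(t)^2-\frac{t_i^2-1}2\,q_i-\frac{t_j^2-1}2\,q_j-\sum_{l\ne i,j}\frac{t_l^2}2\,q_l .
\]
All coefficients on the right are integers, so $\xi(t)$ is rational.
\end{proof}

\begin{lem}\label{l:E}
The image of $\xi_k$ is $E(X)/R^2(X,k)$.
\end{lem}

\begin{proof}
By \eqref{e:der} we have $\partial_iq_j=0$ for all $i,j$, and so $\partial_i\xi(t)=2t_i\,a(t)$.
Thus $\partial\xi(t)=a(t)\otimes\sum t_i\beta_i$, which vanishes if $t$ reduces to an element of $C$.

Conversely, let
\begin{equation}\label{e:coeff}
\xi=\sum_id_ib_i+\sum_ie_ia_i^2+\sum_{i<j}f_{ij}a_ia_j
\end{equation}
lie in $E(X)$, and put $f_{ji}=f_{ij}$.
The coefficient of $a_i$ in $\partial\xi$ vanishes. Since $4\alpha_i=0$, this means that
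\[
d_i\alpha_i+\sum_{j\ne i}f_{ij}\beta_j=0 .
\]
Multiplying by $2$ we get $d_i\beta_i=0$, so $d_i$ is even. Put $f_{ii}=d_i/2$.
Then the reduction of $(f_{ij})$ modulo $2$ is a symmetric matrix whose rows and columns lie in $C$.
In other words, it is a symmetric tensor in $C\otimes C$.

The symmetric tensors in $C\otimes C$ are spanned by the tensors $t\otimes t$ with $t\in C$,
and $t\otimes t$ is the tensor attached in this way to $\xi(t)$.
After subtracting from $\xi$ several classes $\xi(t)$, we may therefore assume that all $f_{ij}$, including the $f_{ii}$, are even.
Then $\xi$ is rational by Lemma \ref{l:rational}\eqref{it:easy}.
\end{proof}

Next we use the fact that finite subgroups of a local Brauer group are cyclic.

\begin{lem}\label{l:local}
For every place $v$ of $k$ we have $\xi_{k_v}=0$.
\end{lem}

\begin{proof}
Write $F=k_v$. The group $\Br F$ has at most one element of order $2$.
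Hence $C_F$ is spanned by the vectors $\varepsilon_i$ such that $\beta_i$ vanishes in $\Br F$,
and the vectors $\varepsilon_i+\varepsilon_j$ ($i\neq j$) such that neither $\beta_i$ nor $\beta_j$ vanishes in $\Br F$.

In the first case $V_i^{\oplus2}$ is admissible over $F$, so $\xi(\varepsilon_i)=2b_i=c_2(V_i^{\oplus2})-a_i^2$ is rational.
In the second case $\alpha_i$ and $\alpha_j$ both have order $4$ in $\Br F\subset\QQ/\ZZ$.
Then $\alpha_i+\alpha_j$ equals $0$ or $2\alpha_i$ in $\Br F$, and Lemma \ref{l:rational}\eqref{it:pair} applies.
\end{proof}

It remains to show that there are few rational classes over $k$.
For $\xi\in E(X)$ written as in \eqref{e:coeff}, we have seen that the $d_i$ are even. We define a homomorphism
\[
\delta\colon E(X)\to\FF_2^m,\qquad \delta(\xi)=(d_1/2,\dots,d_m/2)\bmod2 .
\]
It satisfies $\delta(\xi(t))=t\bmod2$.

\begin{lem}\label{l:global}
We have $\delta(R^2(X,k))\subset C_0$.
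\end{lem}

\begin{proof}
We check this on the generators of Lemma \ref{l:gen}. A product of two divisor classes has all $d_i=0$.
So let $\xi=c_2(W)$, where $W=W_0^{\oplus\mu}$ is admissible over $k$ and
\[
W_0=\Sym^{s_1-1}V_1\otimes\dots\otimes\Sym^{s_m-1}V_m\otimes L(t)
\]
with $s_i\ge1$ and $t\in\ZZ^m$. The rank of $W$ is $N=\mu s_1\cdots s_m$, and its degree $u$ has entries $u_i=s_i-1+2t_i$.

To find $d_i$, specialize the Chern roots of $V_i$ to $\pm x$ and those of the other $V_j$ to $0$.
Then $\xi$ becomes $-d_ix^2$.
The Chern roots of $W$ become $(s_i-1-2l)x$ for $0\le l<s_i$, each with multiplicity $N/s_i$.
Their sum is $0$, and the sum of their squares is $N(s_i^2-1)x^2/3$. Therefore
\[
d_i=\frac{N(s_i^2-1)}6 .
\]
If $s_i$ is odd, then $4\mid d_i$. If $s_i$ is even, then $\mathrm v_2(d_i)=\mathrm v_2(N)-1$. Put
\[
J=\{i: s_i\text{ is even}\}=\{i:u_i\text{ is odd}\}.
\]
We see that $\delta(\xi)$ equals either $0$ or $\sum_{i\in J}\varepsilon_i$, and that it equals $0$ if $8\mid N$.
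Note that $2^{|J|}\mu$ divides $N$. We may assume that $J$ is not empty.

If $|J|\ge3$, then $8\mid N$.
If $J=\{i\}$, then $2\alpha(u)=\beta_i\ne0$, so $4\mid\mu$ and $8\mid N$.
If $J=\{i,j\}$ and $\alpha(u)\ne0$, then $2\mid\mu$, and again $8\mid N$.
Finally, if $J=\{i,j\}$ and $\alpha(u)=0$, then $\alpha_i+\alpha_j\in2\Phi$, so $\varepsilon_i+\varepsilon_j\in C_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We have $C\subset C_{k_v}$ for every $v$.
So Lemmas \ref{l:E} and \ref{l:local} show that $E(X)\subset R^2(X,k_v)$.
Together with Lemma \ref{l:obs} this proves \eqref{it:main-E}.

It follows that $\xi_k$ maps $C$ onto $\Sha^2(X)$.
Its kernel contains $C_0$ by Lemma \ref{l:rational}\eqref{it:pair}.
If $t\in C$ lies in the kernel, then $t=\delta(\xi(t))$ lies in $C_0$ by Lemma \ref{l:global}.
This proves \eqref{it:main-iso}.
\end{proof}

\section{Proofs: the general case}\label{s:general}

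In this section we consider arbitrary flag varieties.
We first compare $\Sha^i(X)$ with the reciprocity obstruction, and then we study the exponent of $\Sha^2(X)$.

\begin{subsec}\label{ss:conj}
\emph{The reciprocity pairing.}
Let $X$ be a smooth projective geometrically connected $k$-variety of dimension $d$, and let $i+j=d+1$.
Put $B=H^{2j}_{\text{\'et}}(X,\QQ/\ZZ(j))$.
For $z_v\in\CH^i(X_{k_v})$ and $\eta\in B$, let $(z_v,\eta)_v$ be the image of $\mathrm{cl}(z_v)\cup\eta$ under
\[
H^{2d+2}_{\text{\'et}}(X_{k_v},\QQ/\ZZ(d+1))\xrightarrow{\ \mathrm{trace}\ }\Br k_v\xrightarrow{\ \inv_v\ }\QQ/\ZZ .
\]
For a fixed $\eta$ this pairing vanishes identically for almost all $v$,
since it factors through the Brauer group of the ring of integers of $k_v$.
We say that a family $(z_v)$ is \emph{orthogonal to the \'etale cohomology of $X$}
if $\sum_v(z_v,\eta)_v=0$ for all $\eta\in B$.
By the reciprocity law for $\Br k$, a family coming from $\CH^i(X)$ has this property.

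Colliot-Th\'el\`ene's conjecture \cite{CT95,CT99} is the following converse.
If $(z_v)$ is orthogonal to the \'etale cohomology of $X$, then for every $n\ge1$ there is $z\in\CH^i(X)$
such that $z$ and $z_v$ have the same class in $H^{2i}_{\text{\'et}}(X_{k_v},\mu_n^{\otimes i})$ for all finite places $v$.
\end{subsec}

\begin{thm}\label{t:rec}
Let $X$ be a flag variety of inner type over $k$, split at all real places.
\begin{enumerate}
\item\label{it:orth} If the cycles $z_v\in\CH^i(X_{k_v})$ all have the same class $\xi\in\CH^i(\Xbar)$,
then $(z_v)$ is orthogonal to the \'etale cohomology of $X$.
\item\label{it:fail} If $\Sha^i(X)\ne0$, then the conjecture of \ref{ss:conj} fails for $X$ in codimension $i$.
\end{enumerate}
\end{thm}

\begin{proof}
Consider the Hochschild--Serre spectral sequence
\[
E_2^{p,q}=H^p\bigl(k,H^q_{\text{\'et}}(\Xbar,\QQ/\ZZ(j))\bigr)\Rightarrow H^{p+q}_{\text{\'et}}(X,\QQ/\ZZ(j)).
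\]
The cohomology of $\Xbar$ is zero in odd degrees, and it equals $\CH^s(\Xbar)\otimes\QQ/\ZZ(j-s)$ in degree $2s$.
In particular the differential $d_2$ vanishes.
For a real place $v$ all classes in $\CH^s(\Xbar)$ are rational over $k_v$,
so the corresponding spectral sequence over $k_v$ degenerates at $E_2$.
For $p\ge3$ the group $E_2^{p,q}$ embeds in the product of its analogues at the real places
\cite[Theorem I.4.10]{Milne}.
Induction on $r$ now shows that all differentials $d_r$ vanish over $k$.
Thus $B$ maps onto the divisible group $E_2^{0,2j}=\CH^j(\Xbar)\otimes\QQ/\ZZ$.

Define $\lambda\colon B\to\QQ/\ZZ$ by $\lambda(\eta)=\sum_v(z_v,\eta)_v$.
Suppose that $\eta$ maps to zero in $E_2^{0,2j}$. Since $E_2^{1,2j-1}=0$, the class $\eta$ has an image
\[
\bar\eta\in E_2^{2,2j-2}=\CH^{d-i}(\Xbar)\otimes\Br k .
\]
Let $\gamma\in\Br k$ be obtained from $\bar\eta$ by taking intersection numbers with $\xi$.
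The spectral sequence is compatible with cup products, so $(z_v,\eta)_v=\inv_v\gamma$ for all $v$.
Hence $\lambda(\eta)=0$. We conclude that $\lambda$ factors through a divisible group.

On the other hand, let $M$ be as in Lemma \ref{l:basic}\eqref{it:split}.
There is $z\in\CH^i(X)$ with geometric class $M\xi$, and then $M^2z_v=Mz$ in $\CH^i(X_{k_v})$ for all $v$.
So $M^2\lambda=0$. It follows that $\lambda=0$, which proves \eqref{it:orth}.

For \eqref{it:fail}, let $\xi$ represent a nonzero element of $\Sha^i(X)$, and choose cycles $z_v$ of class $\xi$.
By \eqref{it:orth}, the conjecture with $n=M$ would give a global cycle whose geometric class is congruent to $\xi$
modulo $M\CH^i(\Xbar)$. Since $M\CH^i(\Xbar)\subset R^i(X,k)$, the class $\xi$ would be rational over $k$, a contradiction.
\end{proof}

We now bound the exponent of $\Sha^2(X)$ for inner type. We treat the varieties of \S\ref{s:obstruction} first,
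and then we reduce the general case to them.

\begin{prop}\label{p:four}
Let $X=\prod\SB_{r_i}(A_i)$ with $\deg A_i\ge r_i+2$. Then $4E(X)\subset R^2(X,k)$.
In particular $4\cdot\Sha^2(X)=0$.
\end{prop}

\begin{proof}
It suffices to prove the inclusion after tensoring with $\ZZ_{(p)}$, for every prime $p$.
So we use coefficients in $\ZZ_{(p)}$, and we replace all Brauer classes by their $p$-primary components.
Define $\beta\colon\CH^1(\Xbar)\otimes\ZZ_{(p)}\to\Br k$ by $\beta(a_i)=r_i\alpha_i$.

Let $\partial\xi=0$, and let $d_i$ be the coefficient of $b_i$ in $\xi$, where $r_i\ge2$.
We claim that some rational class has the form
\begin{equation}\label{e:elim}
2d_ib_i+(\text{a quadratic form in }a_1,\dots,a_m).
\end{equation}
If $\mathrm v_p(d_i)\ge\mathrm v_p(r_i)$, take a multiple of $c_2(V_i\otimes V_i^\vee)=2r_ib_i-(r_i-1)a_i^2$.
Otherwise put $u=p^{\mathrm v_p(d_i)}$, so that $pu$ divides $r_i$.
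By \eqref{e:der}, the coefficient of $a_i$ in $\partial\xi$ is congruent to $-d_i\alpha_i$ modulo the image of $\beta$.
Hence $u\alpha_i$ lies in this image.
So there are a product $L$ of powers of the bundles $\det V_j$ and an integer $\mu$ prime to $p$
such that $W=(\bigwedge^uV_i\otimes L)^{\oplus\mu}$ is admissible over $k$.
Modulo quadratic forms in the $a_j$ we have
\[
c_2(W)\equiv\mu\binom{r_i-2}{u-1}b_i,\qquad
\binom{r_i-2}{u-1}=u\prod_{l=2}^u\frac{r_i-l}l .
\]
Each factor $(r_i-l)/l$ is a $p$-adic unit, because $\mathrm v_p(l)<\mathrm v_p(r_i)$.
Thus a multiple of $c_2(W)$ has the form \eqref{e:elim}, and the claim is proved.

Subtracting the classes \eqref{e:elim} from $2\xi$, we obtain a quadratic form $\xi'$ in the $a_j$.
It satisfies $\partial\xi'=0$ by Lemma \ref{l:obs}, and we must show that $2\xi'$ is rational.
Choose a basis $(\ell_j)$ of $\CH^1(\Xbar)\otimes\ZZ_{(p)}$ such that the image of $\beta$
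is the direct sum of the cyclic groups generated by the $\beta(\ell_j)$. Write
\[
\xi'=\sum_je_j\ell_j^2+\sum_{j<l}f_{jl}\ell_j\ell_l .
\]
The equation $\partial\xi'=0$ gives $2e_j\beta(\ell_j)=0$ and $f_{jl}\beta(\ell_j)=f_{jl}\beta(\ell_l)=0$.

Now $f\ell^2$ is rational whenever $f\beta(\ell)=0$.
Indeed, up to units in $\ZZ_{(p)}$ we may assume that $\ell=c_1(L)$ and that $W=L^{\oplus f}$ is admissible,
and then $f\ell^2=c_1(W)^2-2c_2(W)$.
It follows that the classes $2e_j\ell_j^2$ and
$2f_{jl}\ell_j\ell_l=f_{jl}\bigl((\ell_j+\ell_l)^2-\ell_j^2-\ell_l^2\bigr)$ are rational.
The last assertion of the proposition follows from Lemma \ref{l:obs}.
\end{proof}

\begin{lem}\label{l:retract}
Let $Y$ be a flag variety of a product of groups $\SL_1(D)$, where the $D$ are central simple $k$-algebras.
Then $\Sha^2(Y)$ is a direct summand of $\Sha^2(X)$ for some $X$ as in Proposition \ref{p:four}.
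\end{lem}

\begin{proof}
We give the construction for one algebra $D$; in general one takes the product of these constructions.
The variety $Y$ parametrizes flags of right ideals of reduced dimensions $0=n_0<n_1<\dots<n_s<\deg D$.
Put $r_i=n_i-n_{i-1}$ and $X=\prod_{i=1}^s\SB_{r_i}(M_2(D))$.

Write $D\otimes\kbar=\operatorname{End}(V)$. A geometric point of $X$ is a collection of subspaces $U_i\subset V\oplus V$.
Let $X^0\subset X$ be the open subvariety where the map $\bigoplus U_i\to V$ given by the first projection is injective.
Taking the images of the partial sums $U_1\oplus\dots\oplus U_i$ defines a smooth $k$-morphism $f\colon X^0\to Y$.
Its fibers are homogeneous spaces of unipotent groups, hence affine spaces.
By homotopy invariance \cite[Theorem 52.13]{EKM}, the map $f^*\colon\CH^2(Y_F)\to\CH^2(X^0_F)$ is bijective for every $F$.

Let $\rho\colon\CH^2(X_F)\to\CH^2(Y_F)$ be the restriction to $X^0$ followed by $(f^*)^{-1}$.
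The closure of the graph of $f$ is a correspondence, which defines a map $\sigma\colon\CH^2(Y_F)\to\CH^2(X_F)$ with $\rho\sigma=\mathrm{id}$.
Both maps commute with field extensions, so they induce maps between $\Sha^2(Y)$ and $\Sha^2(X)$.
\end{proof}

\begin{thm}\label{t:inner}
Let $X$ be a flag variety of a simply connected semisimple $k$-group $G$ of inner type.
\begin{enumerate}
\item\label{it:eight} We have $8\cdot\Sha^2(X)=0$.
\item\label{it:cyclic} If the Tits algebras of $G$ generate a cyclic subgroup of $\Br k$, then $\Sha^2(X)=0$.
\end{enumerate}
\end{thm}

\begin{proof}
Proof of \eqref{it:eight}.
Apply Lemma \ref{l:basic}\eqref{it:ext} with $k'=k(\sqrt{-1})$.
It remains to show that $4\cdot\Sha^2(X)=0$ when $k$ is totally imaginary.
Over such a field every anisotropic absolutely simple group has type $A$, see \cite[Theorem 6.25]{PR}.
So the semisimple anisotropic kernel of $G$ is a product of groups $\SL_1(D)$.
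By \cite{CGM} and \cite{Brosnan}, the Chow motive of $X$ is a direct sum of Tate twists of motives
of flag varieties $Y_s$ of this kernel. We obtain isomorphisms
\[
\CH^2(X_F)\cong\bigoplus_s\CH^{2-n_s}((Y_s)_F),\qquad n_s\ge0,
\]
which commute with field extensions. Hence $\Sha^2(X)\cong\bigoplus_s\Sha^{2-n_s}(Y_s)$.
The summands with $n_s>0$ vanish by Lemma \ref{l:basic}\eqref{it:low}.
The others are killed by $4$, by Lemma \ref{l:retract} and Proposition \ref{p:four}.

Proof of \eqref{it:cyclic}.
Let $\xi$ be rational over all completions, and fix a prime $p$.
The $p$-primary part of the group generated by the Tits algebras is a cyclic $p$-group,
so it embeds in $\Br k_v$ for some place $v$.
Then the indices of each Tits algebra over $k$ and over $k_v$ have the same $p$-part.
Write $\xi=-c_2(y)$ with $y\in K(X_{k_v})$ as in \ref{ss:c2}.
By \ref{ss:panin}, there is an integer $\mu$ prime to $p$ such that the image of $\mu y$ in $K(\Xbar)$ comes from $K(X)$.
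Since $c_1(y)=0$, we have $\mu\xi=-c_2(\mu y)$, and this class is rational over $k$.
As $p$ is arbitrary, $\xi$ is rational over $k$.
\end{proof}

Finally we show that there is no such bound for outer type.

\begin{thm}\label{t:outer}
Let $n\ge2$, and let $K/k$ be a cyclic extension of degree $2n$.
Choose four finite places $v_1,\dots,v_4$ which split completely in $K$.
Let $B$ and $B'$ be the division algebras of degree $n$ over $k$ with invariants $\frac1n,-\frac1n$
at $v_1,v_2$ and at $v_3,v_4$, respectively, and split elsewhere. Let $X$ be the Weil restriction
\[
X=R_{K/k}\bigl(\SB_1(B)_K\times_K\SB_1(B')_K\bigr).
\]
Then $\Sha^2(X)$ has an element of order $n$.
\end{thm}

Such an extension $K$ can be found in a cyclotomic extension of $k$, and the places exist by Chebotarev's theorem.

\begin{proof}
Over $K$, and over $k_v$ if $v$ splits completely, $X$ becomes the product $\SB_1(B)^{2n}\times\SB_1(B')^{2n}$.
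Let $h_i$ and $h_i'$, for $i\in\ZZ/2n$, be the hyperplane classes of the factors of $\Xbar$.
We number them so that a generator of $\Gal(K/k)$ adds $1$ to each index. Consider the invariant class
\[
\xi=\sum_ih_i(h'_{i+1}-h'_i)=\sum_i(h_i-h_0)(h'_{i+1}-h'_i).
\]

If $v$ splits completely in $K$, then the divisor classes $h_i-h_0$ and $h'_{i+1}-h'_i$ are rational over $k_v$ by \ref{ss:SB}.
Hence so is $\xi$.
For any other place $v$, both algebras are split over $k_v$.
Then all classes are rational over $K_w$, where $w$ is a place above $v$.
The group $\Gal(K_w/k_v)$ permutes the monomials $h_ih'_j$ freely, so $\xi$ is a norm from $K_w$.
Thus $\xi$ is rational over every $k_v$.

For a class $\zeta$ of codimension $2$ in which the monomials $h_ih'_j$ have integral coefficients, put
\[
\varphi(\zeta)=\sum_{j\in\ZZ/2n}j\cdot(\text{the coefficient of }h_0h_j'\text{ in }\zeta)\ \in\ \ZZ/n .
\]
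Then $\varphi(\xi)=1$. We show that $\varphi$ vanishes on $R^2(X,k)$.
This implies that the order of $\xi$ in the finite group $\Sha^2(X)$ is divisible by $n$, which proves the theorem.
By \ref{ss:c2} it suffices to show that $\varphi(\ch_2y)=0$ for all $y\in K(X)$.

The group $K(\Xbar)$ has a basis consisting of the line bundles $\mathcal O(\lambda,\mu)$
with first Chern class $\sum\lambda_ih_i+\sum\mu_ih'_i$, where $0\le\lambda_i,\mu_i<n$.
The Galois group permutes this basis. Put $|\lambda|=\sum\lambda_i$ and $|\mu|=\sum\mu_i$.
The image of $y$ is Galois invariant, so it is a sum of terms $c\,y_0$,
where $c\in\ZZ$ and $y_0$ is the sum over the Galois orbit of one basis element $\mathcal O(\lambda,\mu)$.
By \ref{ss:SB}, applied over $K$, the coefficient $c$ kills the class $|\lambda|[B]+|\mu|[B']$ in $\Br K$.
Taking invariants at places above $v_1$ and $v_3$, we get
\begin{equation}\label{e:cong}
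c\,|\lambda|\equiv c\,|\mu|\equiv0\pmod n .
\end{equation}

Let $o$ be the length of the orbit, and write $2n=oe$. The sequences $\lambda$ and $\mu$ are periodic with period $o$.
The coefficient of $h_0h_j'$ in $\ch_2y_0$ is $\sum_{i=0}^{o-1}\lambda_i\mu_{i+j}$. Moreover
\[
e\sum_{i=0}^{o-1}\lambda_i=|\lambda|,\qquad
\sum_{l=0}^{2n-1}l\mu_l=e\sum_{l=0}^{o-1}l\mu_l+n(e-1)\sum_{l=0}^{o-1}\mu_l .
\]
Therefore, in $\ZZ/n$,
\[
\varphi(\ch_2y_0)=\sum_{i=0}^{o-1}\lambda_i\sum_{l=0}^{2n-1}(l-i)\mu_l
=|\lambda|\sum_{l=0}^{o-1}l\mu_l-|\mu|\sum_{i=0}^{o-1}i\lambda_i .
\]
By \eqref{e:cong} this element is killed by $c$. Hence $\varphi(\ch_2y)=0$.
\end{proof}

\end{document}
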